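\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\Rl}{R_{\mathrm{lin}}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\tr}{tr}

\title{Beating the linear programming bound\\ for binary linear codes of rate one half}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
At relative distance $\frac12-\frac1\pi$, the second linear programming bound of \cite{mrrw} on the rate of binary codes is $0.5017\ldots$, and the optimum of Delsarte's linear program is exactly $\frac12$ (\cite{salmon1}). We show that binary linear codes with this distance have asymptotic rate at most $0.497$. The proof uses linearity to force cancellation in the weight enumerator at complex arguments.
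\end{abstract}

\section{Introduction}

A binary linear code of length $n$ is a subspace $C$ of $\mathbb F_2^n$. Its minimal distance is the least Hamming weight of a nonzero word in $C$. Write $A_{\mathrm{lin}}(n,d)$ for the largest size of such a code with distance at least $d$. We study the asymptotic rate
\[
\Rl(\delta)=\limsup_{n\to\infty}\frac1n\log_2A_{\mathrm{lin}}(n,\lceil\delta n\rceil),\qquad 0\le\delta\le\tfrac12 .
\]

For almost fifty years the best upper bounds on this function were the two JPL bounds of \cite{mrrw}. They come from Delsarte's linear program \cite{dels} and hold for all codes. Simpler proofs of the first bound were given in \cite{ft,ns}, and Samorodnitsky \cite{sam} explained why it is hard to get more out of these proofs. In 2026 both bounds were improved \cite{openai,ag,gjl}, and Salmon \cite{salmon1,salmon2} then determined the exact asymptotic value of Delsarte's program. Any further improvement needs information which this program does not have.

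For linear codes such information is available in principle, through the hierarchies of linear programs in \cite{cjj,ll}. We are not aware of a published asymptotic bound below Delsarte's, obtained from these hierarchies or otherwise. For the related problem of sphere packing, Zubrilina \cite{zub} has recently gone below the linear programming bound, lowering the base of the exponent by about $10^{-11}$.

We obtain an explicit improvement for linear codes at the distance
\[
\delta_0=\frac12-\frac1\pi=0.181690\ldots,
\]
where the value of Delsarte's program is $\frac12$. The upper bounds on $\Rl(\delta_0)$ compare as follows (the first three are taken from \cite[Table 1]{salmon2}).
\begin{center}
\begin{tabular}{ll}
Second JPL bound \cite{mrrw} & $0.50178$\\
OpenAI \cite{openai} & $0.50055$\\
Optimum of Delsarte's program \cite{salmon1} & $0.5$\\
Theorem~\ref{thm:main} below & $0.497$
\end{tabular}
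\end{center}
Thus the gain over Delsarte's optimum is larger than the whole gap between that optimum and the JPL bound. The result is limited to linear codes and to rates near $\frac12$, and it remains far from the Gilbert--Varshamov lower bound, which is $0.316\ldots$ at $\delta_0$.

\subsection{Background, definitions, and notation}

We write $|x|$ for the Hamming weight of a word $x$, and $H(u)=-u\ln u-(1-u)\ln(1-u)$ for the entropy function in nats.

\emph{Weight enumerators.} Let $C^\perp$ be the dual of a linear code $C$. For any functions $f_i:\{0,1\}\to\mathbb C$ we have the Poisson formula
\begin{equation}\label{eq:poisson}
\sum_{c\in C}\prod_if_i(c_i)=\frac{|C|}{2^n}\sum_{b\in C^\perp}\prod_i\bigl(f_i(0)+(-1)^{b_i}f_i(1)\bigr).
\end{equation}
The weight enumerator of $C$ is $W(X,Y)=\sum_{c\in C}X^{n-|c|}Y^{|c|}$, and we put $W(z)=W(1,z)$. A special case of \eqref{eq:poisson} is the MacWilliams identity
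\begin{equation}\label{eq:macw}
W(z)=\sum_{b\in C^\perp}T_b(z),\qquad T_b(z)=\frac{|C|}{2^n}(1+z)^{n-|b|}(1-z)^{|b|}.
\end{equation}

\emph{A trace inequality.} For matrices $0\preceq A\preceq B$ let $F(A,B)=\tr(AB^{-1/2}AB^{-1/2})$, with the inverse taken on the range of $B$. The function $F$ is jointly convex, and it does not increase when the same partial trace is applied to $A$ and $B$. This is the case $\alpha=2$ of the results of \cite{fl} on the sandwiched R\'enyi divergence.

\section{Linear programming bounds for binary codes}

Delsarte's program uses three facts about $W$. Its coefficients are nonnegative, those of degree $1,\ldots,d-1$ vanish, and the coefficients in the dual expansion \eqref{eq:macw} are nonnegative. At a complex point $z$, the first and the third fact each give an upper bound on $|W(z)|$ by the triangle inequality. We begin with a region of the plane and a harmonic function on it which matches the first bound on one side and the second bound on the other. This is a version for the Hamming cube of the parametrization used for sphere packings in \cite[Section 1.2]{zub}. Potential theory was brought into the study of the binary program in \cite{salmon1,salmon2}.

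\begin{definition}
For $s=\sigma+it$ in the strip $0\le\sigma\le1$, let
\[
Z(s)=\frac{1-s}{\cos(\pi s/2)},\quad \omega(s)=\frac{1-Z(s)}2,\quad z(s)=\frac{\omega(s)}{1-\omega(s)}\cot\frac{\pi s}4,\quad E_0(s)=\int_0^s\omega\,\frac{z'}{z}.
\]
We also use the notation
\[
v=2s-1,\qquad p=e^{i\pi s/2},\qquad q=p^2,\qquad w=p\,\frac{v+q}{1+vq}.
\]
\end{definition}

\begin{lemma}\label{lem:strip}
The functions $\ln z$ and $E_0$ are holomorphic near the closed strip and real on $[0,1]$. They have the following properties.
\begin{enumerate}
\item $z(0)=2/\pi$, $\omega(0)=0$, $\omega(1)=\delta_0$ and $(\ln z)'(1)=-\pi/2$.
\item $z(1-s)=\dfrac{1-z(s)}{1+z(s)}$ and $E_0(s)=E_0(1-s)+\ln\dfrac{1+z(s)}{\sqrt2}$.
\item On the line $\sigma=1$ we have $z(1)\le|z|<1$ and $\Re E_0=\ln\dfrac{1+|z|}{\sqrt2}$.
\item For $0\le\beta\le\delta_0$ let $\chi_\beta=\beta\ln z-E_0$. Then $\Re\chi_\beta$ is nonincreasing in $t\ge0$ on both boundary lines, and $\chi_\beta''(\sigma)\ge0.038(1-\sigma)$ on $[0,1]$. The functions $z$ and $E_0$ are strictly decreasing on $[0,1]$.
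\item For $t>0$ we have $z=-i\,\dfrac{1+w}{1-w}$ and $\Re E_0=\ln\dfrac{\sqrt2}{|1-w|}+\Re G$, where
\[
G=-\ln(1+vq)+\frac v2\artanh q+\frac34\ln(1-q^2)+\frac i\pi\sum_{k\ \mathrm{odd}}\frac{q^k}{k^2}.
\]
\end{enumerate}
\end{lemma}

By item 3, $e^{n\Re E_0}$ on the line $\sigma=1$ is the bound which the triangle inequality gives for a code of rate $\frac12$ with binomial weight distribution. By item 2, the MacWilliams transform acts as $s\mapsto1-s$.

\subsection{Beyond the linear programming bound}

We will show that for a linear code, $|W(z(s))-1|$ is exponentially smaller than $e^{n\Re E_0(s)}$ along a horizontal segment which crosses the strip. Linearity enters through the next lemma. It is an analog of an inequality for theta functions which follows from their duplication formula (the change of variables behind that formula is also the basis of \cite{rsd}). The right hand side is a joint weight enumerator \cite{mms}, so the lemma belongs to the second level of the hierarchies in \cite{cjj,ll}.

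\begin{lemma}\label{lem:dup}
For a complex number $w$ with $|w|<1$, let
\[
J=\frac{|1+w^2|+|1-w^2|}2,\qquad D=\frac{|1+w^2|-|1-w^2|}2,
\]
\[
Q(0,0)=J+|w|,\qquad Q(1,0)=|w|-D,\qquad Q(0,1)=|w|+D,\qquad Q(1,1)=J-|w|.
\]
Then every linear code $C$ satisfies
\[
\bigl|W\bigl(1-w,-i(1+w)\bigr)\bigr|^2\le|C|\sum_{b\in C^\perp}\sum_{c\in C}\prod_iQ(c_i,b_i).
\]
\end{lemma}

To estimate the inner sum we use a linearized form, for two blocks of coordinates, of the bound of \cite{mrrw} for constant weight codes. We prove it by the method of Alrabiah and Guruswami \cite{ag}.

\begin{lemma}\label{lem:blocks}
Let $\lambda=1.142$. Split the coordinates into two blocks of sizes $n_0,n_1$. Let $\mathcal A$ be a set of words with pairwise distances at least $\delta_0n$, each of which has weight $\alpha_jn_j$ on block $j$. Put $V=\frac1n\sum_j2n_j\alpha_j(1-\alpha_j)$. Then, uniformly in all these data,
\[
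|\mathcal A|\le\exp\bigl(\lambda n\max(V-\delta_0,0)+o(n)\bigr).
\]
\end{lemma}

From now on let
\[
\eta=0.0021,\qquad E_1(s)=E_0(s)-\eta s-\frac\eta\pi\sin\pi s .
\]

\begin{proposition}\label{pro:cancel}
The following hold uniformly on the segment $s=\sigma+\frac65i$, $0\le\sigma\le1$.
\begin{enumerate}
\item $|w|\le0.404$ and $\Re E_1\ge\ln\dfrac{\sqrt2}{|1-w|}+0.0063$.
\item Let $C$ be a linear code with distance at least $\delta_0n$, and assume that $W(y)\le1+\bigl(\frac{1+y}{\sqrt2}\bigr)^n$ for $0\le y\le1$. Then $|W(z(s))-1|\le e^{n\Re E_1(s)+o(n)}$.
\end{enumerate}
\end{proposition}

A contour integral turns this saving into a bound on the rate.

\begin{theorem}\label{thm:main}
$\displaystyle \Rl\Bigl(\frac12-\frac1\pi\Bigr)\le\frac12-\frac{\eta}{\ln2}<0.497$.
\end{theorem}

\begin{corollary}\label{cor:half}
For $0<\delta\le\delta_0$ we have $\Rl(\delta)\le1-0.503\,\delta/\delta_0$. In particular, every sufficiently long binary linear code of rate at least $\frac12$ has relative distance less than $0.1807$.
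\end{corollary}

\noindent\emph{Discussion.}

\noindent-- At rate $\frac12$ the second JPL bound allows relative distance about $0.1825$, and Delsarte's program allows $0.1816\ldots$.

\noindent-- The idea of replacing a sign condition in the linear program by cancellation at complex arguments is due to Zubrilina \cite{zub}. Our use of saddle points to establish positivity also follows her paper. There the cancellation comes from high moments and is available only far out along the strip. Lemma~\ref{lem:dup} needs a single squaring and gives cancellation at height $\frac65$. A saving at height $t$ enters the final bound with a factor of about $e^{-\pi t}$, so the height matters a great deal.

\noindent-- We have not optimized the constants. The numerical part of the proof consists of Taylor estimates and values of elementary functions.

\section{Proofs}

\subsubsection*{Proof of Lemma~\ref{lem:strip}}

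Write $\pi(1-s)/2=a+ib$, so that $0\le a\le\pi/2$ and $Z=\frac2\pi(a+ib)/\sin(a+ib)$. Since $|\sin(a+ib)|^2=\sin^2a+\sinh^2b\ge\frac4{\pi^2}a^2+b^2$, we have $|Z|<1$ on the strip, except that $Z(0)=1$. At $s=0$ the simple zero of $\omega$ cancels the pole of the cotangent. So $z$ is holomorphic and has no zeros. Item 1 follows by direct computation, using $Z'(1)=0$.

We have $Z=(1-v)p/(1+q)$ and $\cot(\pi s/4)=-i(1+p)/(1-p)$. Substitution gives $z=-i(1+w)/(1-w)$, as an identity of meromorphic functions. The map $s\mapsto1-s$ takes $w$ to $-i/w$, which gives the first identity in item 2. In particular $z(\frac12)=\sqrt2-1$, so the second identity holds at $s=\frac12$. Its derivative is equivalent to $Z(1-s)=(1-\omega)z+\omega/z$, and here both sides equal $s/\sin(\pi s/2)$.

Let $\tau=\pi t/2$. On the line $\sigma=1$ the function $Z$ takes the real value $Z_t=t/\sinh\tau$, which decreases from $2/\pi$ to $0$. The cotangent has modulus $1$ and real part $1/\cosh\tau$. Hence $|z|=\omega/(1-\omega)$ increases from $z(1)$ towards $1$, and $d\Re E_0=\omega\,d\ln|z|=d\ln(1+|z|)$. Item 2 gives the value at $t=0$, and item 3 follows.

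For item 5, note that
\[
E_0'=\Bigl(-\ln(1-\omega)+\frac12\ln\cot\frac{\pi s}4\Bigr)'+\frac{\pi(1-s)}{2\sin\pi s}.
\]
For $t>0$ the last term has the antiderivative $-(1-s)\artanh q+\frac i\pi\sum_{k\ \mathrm{odd}}q^k/k^2$. Also
\[
\frac{1-w}{1-\omega}=\frac{2(1-p)(1+q)}{1+vq}.
\]
Collecting terms gives item 5 up to an additive constant. Letting $t\to\infty$ in item 3 shows that the constant is as stated.

It remains to prove item 4. On the line $\sigma=1$ we have $d\Re\chi_\beta=(\beta-\omega)\,d\ln|z|\le0$. On the line $\sigma=0$ put $\alpha=(1-Z_t^2)/2$ and $c=1/\cosh\tau$. Items 2 and 3 give
\[
\Re\chi_\beta(it)=\frac\beta2\ln(1-\alpha-\alpha c)+\frac{1-\beta}2\ln(1-\alpha+\alpha c).
\]
This expression decreases in $\alpha$, and $\alpha$ increases with $t$. Since $Z_t\ge2c/\pi$, we have
\[
2(1-\alpha)-4\alpha c=1-2c+(1+2c)Z_t^2\ge1-2c+0.4c^2+0.8c^3>0 .
\]
Thus $1-\alpha-\alpha c\ge\frac13(1-\alpha+\alpha c)$. The partial derivative of the expression in $c$ is therefore at least $\frac\alpha2(1-4\beta)\ge\frac1{25}$, where we used $\alpha\ge0.297$.

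Now let $f=\chi_\beta-\frac1{25}\tan\frac{\pi(1-s)}4$. The real part of the tangent is $c$ on $\sigma=0$ and $0$ on $\sigma=1$. So $\Im f'=-\partial_t\Re f$ is nonnegative on both boundary lines for $t\ge0$. This function is harmonic and bounded, and it vanishes on $[0,1]$. Hence it is nonnegative on the upper half of the strip, which implies $f''\ge0$ on $[0,1]$. Therefore $\chi_\beta''(\sigma)\ge\frac{\pi^3}{800}(1-\sigma)\ge0.038(1-\sigma)$. Finally, $\chi_0'(0)=0$, so $\chi_0'=-E_0'=-\omega z'/z$ is positive on $(0,1]$. Since $\omega$ and $z$ are positive there, both $E_0$ and $z$ are strictly decreasing. \qed

\subsubsection*{Proofs of Lemma~\ref{lem:dup} and Lemma~\ref{lem:blocks}}

\noindent\textbf{Proof of Lemma~\ref{lem:dup}.} Let $X=1-w$ and $Y=-i(1+w)$. Writing a pair of codewords as $(c,c+a)$, we get
\[
W(X,Y)^2=\sum_{a\in C}(XY)^{|a|}\sum_{c\in C}\ \prod_{i:\,a_i=0}f(c_i),\qquad f(0)=X^2,\quad f(1)=Y^2 .
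\]
By \eqref{eq:poisson}, the inner sum is a polynomial with nonnegative coefficients in $f(0)+f(1)=-4w$ and $f(0)-f(1)=2(1+w^2)$. We replace these two numbers, and $XY$, by their absolute values. This gives
\[
|W(X,Y)|^2\le\sum_{c\in C}\sum_{a\in C}|1-w^2|^{|a|}\prod_{i:\,a_i=0}\bigl(2|w|+(-1)^{c_i}|1+w^2|\bigr).
\]
Now apply \eqref{eq:poisson} to the sum over $a$. The factor of coordinate $i$ becomes
\[
2|w|+(-1)^{c_i}|1+w^2|+(-1)^{b_i}|1-w^2|=2(-1)^{c_ib_i}Q(c_i,b_i).
\]
The product of the signs is $1$, because $b$ is orthogonal to $c$. \qed

\medskip
\noindent\textbf{Proof of Lemma~\ref{lem:blocks}.} Let $g(\theta)=H\bigl((1-\sqrt{1-\theta^2})/2\bigr)$. We first check that
\begin{equation}\label{eq:g}
\Delta(\theta):=\lambda(\theta^2/2+\delta_0\theta)-g(\theta)\ge0\qquad(0\le\theta\le1).
\end{equation}
The function $g''(\theta)=\sum_{k\ge0}(1-\theta^2)^k/(2k+3)$ is decreasing, so $\Delta$ is first concave and then convex. At $\theta=0.457$ we have $g=0.21373\ldots$, $g'=0.7292\ldots$ and $g''<0.76$. Hence this point is in the convex part, and $\Delta>0.0003$ and $0<\Delta'<0.0002$ there. The tangent at this point shows that $\Delta>0$ on the convex part. Since $\Delta(0)=0$, \eqref{eq:g} follows.

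Let $V_j=2\alpha_j(1-\alpha_j)$. For $\theta\in[0,1]$ put $\theta_j=\min(\theta,\sqrt{2V_j})$ and
\[
e(\theta)=\sum_j\frac{n_j}n\cdot\frac{V_j-\theta_j^2/2}{1+\theta_j}=\frac1{1+\theta}\Bigl(V-\sum_j\frac{n_j}n\cdot\frac{\theta_j^2}2\Bigr).
\]
We have $e(1)=0$. Take the least $\theta$ with $e(\theta)\le\delta_0-n^{-1/4}$. Either $\theta=0$ or equality holds, and in both cases \eqref{eq:g} gives
\[
\sum_jn_jg(\theta_j)\le\lambda n\max(V-\delta_0,0)+o(n).
\]
So it suffices to show that $\ln|\mathcal A|\le\sum_jn_jg(\theta_j)+o(n)$.

Choose unit vectors $u_{j,0},u_{j,1}\in\mathbb R^2$ for which $M_j=(1-\alpha_j)u_{j,0}u_{j,0}^T+\alpha_ju_{j,1}u_{j,1}^T$ has determinant $\theta_j^2/4$. For $x\in\mathcal A$ let $u_x=\bigotimes_iu_{j(i),x_i}$, where $j(i)$ is the block of $i$. Put
\[
M=\frac1{|\mathcal A|}\sum_xu_xu_x^T,\qquad m_x=|\mathcal A|^{-1/2}M^{-1/2}u_x,\qquad P(x,y)=\frac{\langle u_x,m_y\rangle^2}{|\mathcal A|}.
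\]
Then $\sum_xm_xm_x^T\preceq I$, and $P$ is a probability distribution on $\mathcal A\times\mathcal A$. We have $P(x_i=y_i)=\sum_aF(M^{i,a},M)$, where $M^{i,a}$ is the part of the sum defining $M$ in which $x_i=a$. Trace out all factors except the $i$th, and use convexity to average over $i$ in block $j$. This shows that the average of $P(x_i\ne y_i)$ over the block is at most the same probability for the two vectors $u_{j,0},u_{j,1}$ with weights $1-\alpha_j,\alpha_j$. The latter is twice the square of the off-diagonal entry of $L^{1/2}$, where $L$ is their weighted Gram matrix. Since $L^{1/2}=(L+\frac{\theta_j}2I)/\sqrt{1+\theta_j}$, it equals $(V_j-\theta_j^2/2)/(1+\theta_j)$.

The expected distance between $x$ and $y$ is therefore at most $e(\theta)n$. By the assumption on distances, $P(x=y)\ge n^{-1/4}$.

Expand $u_x$ in the tensor products of eigenvectors of the $M_j$. The squared coefficients form a product distribution. Under it, the expected number of factors in block $j$ belonging to the smaller eigenvalue is $n_j\bigl(1-\sqrt{1-\theta_j^2}\bigr)/2$, for every $x\in\mathcal A$. Let $\Pi$ project onto the products in which both numbers are within $n^{2/3}$ of their expectations. Then $\tr\Pi\le\exp(\sum_jn_jg(\theta_j)+o(n))$, and $\|u_x-\Pi u_x\|^2=O(n^{-1/3})$ by Chebyshev's inequality. Hence
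\[
n^{-1/4}\le\frac1{|\mathcal A|}\sum_x\langle u_x,m_x\rangle^2\le\frac2{|\mathcal A|}\sum_x\|\Pi m_x\|^2+O(n^{-1/3})\le\frac{2\tr\Pi}{|\mathcal A|}+O(n^{-1/3}),
\]
which gives the required bound. \qed

\subsubsection*{Proof of Proposition~\ref{pro:cancel}}

On the segment $v=\xi+2.4i$, where $\xi=2\sigma-1\in[-1,1]$, and $q=ire^{i\pi\xi/2}$, where $r=e^{-6\pi/5}=0.023054\ldots$. Put
\[
x=\xi^2,\qquad S=\cos\frac{\pi\xi}2,\qquad U=\xi\sin\frac{\pi\xi}2 .
\]
Then $\Re(vq)=-r(U+2.4S)$ and
\[
|v+q|^2=5.76+x+r^2+2r(2.4S-U),\qquad|1+vq|^2=1+r^2(5.76+x)-2r(U+2.4S).
\]
We will use the following estimates, which come from the Taylor series and from the inequalities $S\le1-x$ and $U\ge x$:
\begin{gather*}
1-1.234x+0.232x^2\le S\le1-x,\qquad\max(x,\ 1.5707x-0.646x^2)\le U\le1.571x,\\
2.4-1.49x\le U+2.4S\le2.4-1.34x,\qquad\cos\pi\xi\ge1-4.935x+2.72x^2 .
\end{gather*}
They give
\begin{gather*}
5.871+0.79x\le|v+q|^2\le5.8712+0.844x,\\
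0.8924+0.0623x\le|1+vq|^2\le0.89241+0.0693x .
\end{gather*}
Since $|p|^2=r$, it follows that $0.1516\le|w|^2\le0.1517(1+0.074x)$. Hence
\begin{equation}\label{eq:w}
0.389\le|w|\le0.3895+0.0145x\le0.404 .
\end{equation}

\emph{The first claim.} Let $\kappa=1-|1+vq|^2\ge0.10759-0.0693x$. We have $-\ln|1+vq|\ge\kappa/2+\kappa^2/4$. In each of the other three series in $G$ we keep only the first term, at a total cost below $10^{-5}$. Thus
\[
\Re G\ge\frac r2U+r\Bigl(1.2-\frac1\pi\Bigr)S-\frac{r^2}2(5.76+x)+\frac{\kappa^2}4+\frac34r^2\cos\pi\xi-10^{-5}.
\]
On the other hand,
\[
\Re(E_0-E_1)=\eta\sigma+\frac\eta\pi\cosh\Bigl(\frac{6\pi}5\Bigr)S\le0.00105(1+|\xi|)+0.014506\,S .
\]
After subtraction the coefficient of $S$ is at least $0.00582$. Substituting the lower bounds for $U$, $S$, $\kappa$ and $\cos\pi\xi$, we obtain
\[
\Re E_1-\ln\frac{\sqrt2}{|1-w|}\ge0.0065+0.0049\xi^2-0.0039\xi^4-0.00105|\xi| .
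\]
For $|\xi|\le0.9$ the right side is at least $0.0065+0.0017\xi^2-0.00105|\xi|>0.0063$. For $|\xi|\ge0.9$ it is at least $0.0065+0.001\xi^2-0.00105|\xi|>0.0063$. With \eqref{eq:w}, this proves the first claim.

\emph{The second claim.} We start with bounds on the numbers $J$ and $D$ of Lemma~\ref{lem:dup}. They satisfy
\[
J\ge1,\qquad JD=\Re w^2,\qquad J^2+D^2=1+|w|^4 .
\]
In particular $|D|\le|w|^2\le0.164$ and $J^2\le1.027$. Both $J$ and $|D|$ are even in $\xi$, so assume for the moment that $\xi\ge0$. Then
\[
\arg p=\frac\pi4(1+\xi),\qquad\frac\pi2-\frac\xi{2.4}\le\arg(v+q)\le\frac\pi2,\qquad-0.06\le\arg(1+vq)\le0 .
\]
Hence $\arg w^2=\frac{3\pi}2+\vartheta$ with $0.737\xi\le\vartheta\le\frac\pi2+0.12$, and $\Re w^2=|w|^2\sin\vartheta\ge0.67\xi|w|^2$. So $D^2\ge0.437x|w|^4$. Since $|w|^4\le0.023013(1+0.154x)$, we get $J^2\le1.023013-0.0065x$, and therefore
\begin{equation}\label{eq:J}
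J\le1.01145-0.0032x .
\end{equation}
By \eqref{eq:w} and \eqref{eq:J}, for either sign of $\xi$,
\[
\rho_0:=\frac{Q(1,0)}{Q(0,0)}\in[0.167,\,0.41],\qquad\rho_1:=\frac{Q(0,1)}{Q(1,1)}\in[0.167,\,1].
\]

Next, let $f(\rho)=\exp\bigl((2\lambda+\ln\rho)^2/(8\lambda)\bigr)$, which is the maximum over real $\alpha$ of $\rho^\alpha e^{2\lambda\alpha(1-\alpha)}$. As a function of $\ln\rho$, the quantity $\ln\bigl(f(\rho)/(1+\rho)\bigr)$ has second derivative $\frac1{4\lambda}-\frac\rho{(1+\rho)^2}$. So it is convex up to a point $\rho>0.47$, and concave from there to $\rho=1$, where its derivative vanishes. The values of $f(\rho)/(1+\rho)$ at $0.167$, $0.41$ and $1$ are $0.8801\ldots$, $0.8768\ldots$ and $0.8850\ldots$. Hence
\begin{align*}
Q(0,0)f(\rho_0)&\le a_0:=0.8802\,(J+2|w|-D),\\
Q(1,1)f(\rho_1)&\le a_1:=0.8851\,(J+D).
\end{align*}

Fix $b\in C^\perp$, and split the coordinates into two blocks according to the value of $b_i$. Group the words $c\in C$ by the fractions $\alpha_0,\alpha_1$ of the two blocks on which $c$ differs from $b$. There are at most $(n+1)^2$ groups, and Lemma~\ref{lem:blocks} applies to the translate of each group by $b$. Since $\rho_0,\rho_1\le1$, we obtain
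\[
\sum_{c\in C}\prod_iQ(c_i,b_i)\le e^{o(n)}\Bigl(Q(0,0)^{n-|b|}Q(1,1)^{|b|}+e^{-\lambda\delta_0n}a_0^{n-|b|}a_1^{|b|}\Bigr).
\]
To sum over $b$ we use \eqref{eq:poisson} and the assumption on $W$. For $u_0\ge u_1\ge0$ they give
\[
|C|\sum_{b\in C^\perp}u_0^{n-|b|}u_1^{|b|}=W(u_0+u_1,u_0-u_1)\le(u_0+u_1)^n+(\sqrt2\,u_0)^n .
\]
We have $0.42\le a_1/a_0\le1$, so $\sqrt2\,a_0\le a_0+a_1$. Lemma~\ref{lem:dup} now yields
\[
|1-w|^{2n}|W(z)|^2\le e^{o(n)}\,2^n\max\Bigl(J,\ \frac{J+|w|}{\sqrt2},\ \frac{e^{-\lambda\delta_0}(a_0+a_1)}2\Bigr)^n .
\]
Here $e^{-\lambda\delta_0}/2<0.40632$. So the last two entries of the maximum are at most
\[
0.7173\,J+0.7153\,|w|+0.002\,|D|\le1.0045+0.0081x\le1.0126 ,
\]
and $J$ is at most $1.0126$ as well. Since $\frac12\ln1.0126<0.0063$, the first claim gives $|W(z)|\le e^{n\Re E_1+o(n)}$. It also gives $\Re E_1>0$, because $|1-w|<\sqrt2$. The second claim follows. \qed

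\subsubsection*{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:half}}

Fix $\delta$ with $\delta_0<\delta<\frac12$. We will show that $\Rl(\delta)\le\frac12-\frac\eta{\ln2}$. Put
\[
m(y)=\Bigl(e^{-\eta}\,\frac{1+y}{\sqrt2}\Bigr)^n,\qquad L(y)=\frac{W(y)-1}{m(y)}\qquad(0\le y\le1).
\]
If the claim fails, then for infinitely many $n$ there is a linear code with distance at least $\delta n$ and $L(1)>1$. A code of dimension at least $2$ has a subcode of codimension $1$ which retains at least a third of $\max L$, by averaging. In dimension $1$ we have $\max L\le\exp\bigl(n(\frac12\ln2+\eta-H(\delta))\bigr)<1$. Passing to a subcode, we may therefore assume that
\begin{equation}\label{eq:norm}
\tfrac13\le\max_{0\le y\le1}L(y)\le1 .
\end{equation}
In particular Proposition~\ref{pro:cancel} applies. We will show in four steps that $\max L$ is exponentially small. The letter $\gamma$ denotes positive constants which are independent of $n$ and may change from line to line.

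\medskip
\emph{The first step: saddle points.} For a small constant $\e\in(0,\eta)$ let $E(s)=E_1(s)+\e s(1-s)$. Note that $\Re E\ge\Re E_1$ on the strip, that $E(0)=0$, and that $E<0$ on $(0,1]$. For $\beta\ge0$ define
\begin{align*}
\phi_\beta(s)&=\ln\frac{1+z(s)}{\sqrt2}+\beta\ln\frac{1-z(s)}{1+z(s)}-\eta-E(s)\\
&=\chi_\beta(1-s)-\eta(1-s)+\frac\eta\pi\sin\pi s-\e s(1-s).
\end{align*}
With $N=|C|2^{-n/2}e^{\eta n}$ and $\beta=|b|/n$, we have
\begin{equation}\label{eq:Tb}
T_b(z(s))=Ne^{n(E(s)+\phi_\beta(s))},\qquad m(z(\sigma))=e^{n(E(\sigma)+\phi_0(\sigma))}.
\end{equation}
Let $0\le\beta\le\delta_0$. By Lemma~\ref{lem:strip}, $\Re\phi_\beta$ is nonincreasing in $t\ge0$ on both boundary lines. Moreover, since $\eta\pi^2<0.021$,
\[
\phi_\beta''(\sigma)\ge0.017\sigma+2\e,\qquad\phi_\beta'(1)\ge\e,\qquad\phi_\beta'(0)=\frac\pi2(\beta-\delta_0)+2\eta-\e .
\]

Since $z(1)=\delta_0/(1-\delta_0)$, we can fix $\sigma_1\in(\frac12,1)$ with $z(\sigma_1)<\delta/(1-\delta)$. If $\e$ were $0$, the function $\phi_0$ would be strictly convex with $\phi_0(1)=\phi_0'(1)=0$, and hence positive on $[0,1)$. We fix $\e$ so small that
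\begin{equation}\label{eq:phi0}
\phi_0>0\quad\text{on }[0,\sigma_1].
\end{equation}

Let $\mathcal R$ be the rectangle $0\le\sigma\le1$, $|t|\le\frac65$. We claim that on its top side
\begin{equation}\label{eq:top}
\Re\phi_\beta<\min_{[0,1]}\phi_\beta\qquad(0\le\beta\le\delta_0).
\end{equation}
The left side is linear in $\beta$ and the right side is concave, so it suffices to check $\beta=0$ and $\beta=\delta_0$. We have $|1\pm z|=\sqrt2\,|1\mp iw|/|1-w|$. By the first claim of Proposition~\ref{pro:cancel},
\[
\Re\phi_\beta\le(1-\beta)\ln|1-iw|+\beta\ln|1+iw|-\tfrac12\ln2-\eta .
\]
For $\beta=0$ this is less than $-\eta$, while $\min\phi_0\ge-\e/4$. For $\beta=\delta_0$ we use $|1-iw|^2+|1+iw|^2=2(1+|w|^2)$ to bound it by
\[
\tfrac12\ln(1+|w|^2)-\tfrac12H(\delta_0)-\eta<-0.16-\eta .
\]
Without the $\e$ term, $\phi_{\delta_0}$ is increasing on $[0,1]$. Hence $\min\phi_{\delta_0}\ge\frac12\ln2-H(\delta_0)-\eta-\e/4>-0.13-\eta$. This proves \eqref{eq:top}.

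Define $\beta_1<\delta_0$ by $\phi_{\beta_1}'(0)=0$. For $\beta\le\beta_1$, the minimum $\mu_\beta$ of $\phi_\beta$ on $[0,1]$ is attained at a nondegenerate critical point $\sigma_\beta\in[0,1)$. We join $\sigma_\beta$ to the corner $\frac65i$ by a polygonal path $\Gamma_\beta$ on which $\Re\phi_\beta<\mu_\beta$ and $t>0$, except at $\sigma_\beta$ itself. Start with a short vertical segment. Its endpoint lies in some component of $\{s\in\mathcal R:\ t\ge0,\ \Re\phi_\beta<\mu_\beta\}$. This component avoids the real axis, so by the minimum principle it meets the top side or a vertical side of $\mathcal R$. From there we go up the side and along the top, using monotonicity and \eqref{eq:top}.

The same path works for all nearby $\beta$, once its vertical segment is moved to the new critical point. By compactness there is $\beta_2\in(\beta_1,\delta_0)$ for which the following hold uniformly in $\beta\in[0,\beta_2]$. The function $\phi_\beta$ has a real critical point $\sigma_\beta<1$, slightly negative if $\beta>\beta_1$, with value $\mu_\beta$. The path $\Gamma_\beta$ has bounded length, and it starts with a vertical segment of length at least $\gamma$ on which $\Re\phi_\beta\le\mu_\beta-\gamma t^2$. On the rest of the path, $t\ge\gamma$ and $\Re\phi_\beta\le\mu_\beta-\gamma$.

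\medskip
\emph{The second step: two contour integrals.} Call $b\in C^\perp$ \emph{short} if $\beta=|b|/n\le\beta_2$, and \emph{long} otherwise. Let
\[
W_{\rm long}=\sum_{b\text{ long}}T_b,\qquad K=1+\max_{0\le y\le2/\pi}W_{\rm long}(y).
\]
Consider the function $\Psi(s)=e^{-nE(s)}\bigl(W(z(s))-1\bigr)$ on the boundary of $\mathcal R$. On the right side $|\Psi|\le1$, by \eqref{eq:norm} and item 3 of Lemma~\ref{lem:strip}. On the top and bottom sides $|\Psi|\le e^{o(n)}$, by Proposition~\ref{pro:cancel} and conjugation.

On the left side let $\rho=|z(1-s)|$ and $y=(1-\rho)/(1+\rho)$. By items 2 and 3 of Lemma~\ref{lem:strip}, $0<y\le2/\pi$ and
\[
e^{\Re E_0}=\frac{|1+z|(1+\rho)}2=\frac{|1+z|+|1-z|}2\ge1,\qquad|T_b(z)|=e^{n\Re E_0}\,T_b(y).
\]
Also $\Re E\ge\Re E_0$ there. Hence, by \eqref{eq:macw} and \eqref{eq:Tb}, on the left side
\[
\Psi(s)=N\sum_{b\text{ short}}e^{n\phi_\beta(s)}+O(K).
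\]

In the identity $\oint\Psi\,ds=0$ we replace the left side, separately for each short $b$, by $\Gamma_\beta$ and its conjugate. By Laplace's method, the upward integral of $e^{n\phi_\beta}$ along this contour is
\[
i\,e^{n\mu_\beta}\sqrt{\frac{2\pi}{n\phi_\beta''(\sigma_\beta)}}\,\bigl(1+o(1)\bigr),
\]
uniformly in $\beta$. These terms do not cancel, so
\begin{equation}\label{eq:short}
N\sum_{b\text{ short}}e^{n\mu_\beta}\le Ke^{o(n)}.
\end{equation}

Next we make the same deformations in Cauchy's formula for $\Psi(\sigma)$, where $0<\sigma<1$. The term of $b$ picks up a residue exactly when $\sigma_\beta>\sigma$. If $\sigma_\beta$ is within $1/n$ of $\sigma$, we first move the vertical segment away from $\sigma$ by $1/n$, to the left in case of equality. This changes $|e^{n\phi_\beta}|$ by a bounded factor. Each deformed integral is then $O(ne^{n\mu_\beta})$, and \eqref{eq:short} gives
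\begin{equation}\label{eq:cauchy}
W(z(\sigma))-1=\sum_{b\text{ short},\ \sigma_\beta>\sigma}T_b(z(\sigma))+O\bigl(Ke^{nE(\sigma)+o(n)}\bigr),
\end{equation}
uniformly for $\sigma$ in compact subsets of $(0,1)$.

\medskip
\emph{The third step: $K=e^{o(n)}$.} All the terms $T_b(y)$ are nonnegative on $[0,1]$. So \eqref{eq:cauchy} implies
\begin{equation}\label{eq:long}
W_{\rm long}(z(\sigma))\le1+Ke^{nE(\sigma)+o(n)}.
\end{equation}
Fix $\sigma_2\in(0,\frac12)$. For $y\le z(\frac12)=\sqrt2-1$ we have $W_{\rm long}(y)\le W(y)\le2$, by \eqref{eq:norm}. For $z(\frac12)\le y\le z(\sigma_2)$, \eqref{eq:long} gives $W_{\rm long}(y)\le1+Ke^{-\gamma n}$.

Now let $z(\sigma_2)\le y\le z(0)=2/\pi$. The ratio $T_b(y)/T_b(z(\sigma_2))$ is nonincreasing in $|b|$. The function $(1+y)^{1-\beta_2}(1-y)^{\beta_2}$ is increasing up to $y=1-2\beta_2>2/\pi$. So for long $b$ the ratio is at most
\[
\exp\bigl(n(\phi_{\beta_2}(0)-\phi_{\beta_2}(\sigma_2)-E(\sigma_2))\bigr)\le e^{-\gamma n-nE(\sigma_2)},
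\]
where we used that $\phi_{\beta_2}$ is convex and $\phi_{\beta_2}'(0)>0$. By \eqref{eq:long} at $\sigma_2$, we get $W_{\rm long}(y)\le e^{-nE(\sigma_2)}+Ke^{-\gamma n}$ in this range.

Altogether $K\le3+e^{-nE(\sigma_2)}+Ke^{-\gamma n}$ for large $n$. Hence $\limsup\frac1n\ln K\le-E(\sigma_2)$. Letting $\sigma_2\to0$ gives $K=e^{o(n)}$.

\medskip
\emph{The fourth step: $L$ is small.} Let $y_*=\delta/(1-\delta)$. Every nonzero codeword has weight at least $\delta n$. So for $y\le z(\sigma_1)<y_*$,
\[
L(y)\le L(y_*)\Bigl(\frac{y^\delta(1+y_*)}{y_*^\delta(1+y)}\Bigr)^n\le e^{-\gamma n}.
\]

Fix $\sigma_2>0$ with $z(\sigma_2)\ge\frac12$, and write $\ell_b(\sigma)=T_b(z(\sigma))/m(z(\sigma))=Nz(1-\sigma)^{|b|}$. This function is nondecreasing in $\sigma$. Dividing \eqref{eq:cauchy} by $m(z(\sigma))$ and using \eqref{eq:Tb} and \eqref{eq:phi0}, we get
\[
L(z(\sigma))=\sum_{b\text{ short},\ \sigma_\beta>\sigma}\ell_b(\sigma)+O(e^{-\gamma n})\qquad(\sigma_2\le\sigma\le\sigma_1).
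\]
The terms with $\sigma_\beta>\sigma_1$ are bounded by their values at $\sigma_1$, which add up to $L(z(\sigma_1))+O(e^{-\gamma n})=O(e^{-\gamma n})$. A term with $\sigma<\sigma_\beta\le\sigma_1$ is at most
\[
\ell_b(\sigma_\beta)=Ne^{n(\mu_\beta-\phi_0(\sigma_\beta))}\le e^{-\gamma n}Ne^{n\mu_\beta}.
\]
By \eqref{eq:short} the sum of these terms is exponentially small too. Thus $L(y)\le e^{-\gamma n}$ for all $y\le y_2:=z(\sigma_2)$.

Finally, $W(y)/m(y)$ is nonincreasing on $[0,1]$, by \eqref{eq:macw}. So for $y\ge y_2$ we have $L(y)\le L(y_2)+1/m(y_2)\le e^{-\gamma n}$, since $y_2\ge\frac12$. This contradicts \eqref{eq:norm}, and shows that $\Rl(\delta)\le\frac12-\frac\eta{\ln2}$ for $\delta_0<\delta<\frac12$.

\medskip
To finish, let $0<\delta'\le\delta_0<\delta$. Shortening a linear code with distance at least $\delta'n$ to length $\lfloor n\delta'/\delta\rfloor$ does not decrease its distance and does not increase its codimension. Hence $1-\Rl(\delta')\ge\frac{\delta'}\delta(1-\Rl(\delta))$. Letting $\delta\to\delta_0$, we obtain
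\[
\Rl(\delta')\le1-\frac{\delta'}{\delta_0}\Bigl(\frac12+\frac\eta{\ln2}\Bigr).
\]
The case $\delta'=\delta_0$ is Theorem~\ref{thm:main}. Since $\eta/\ln2>0.003$ and $0.503\cdot0.1807/\delta_0>\frac12$, Corollary~\ref{cor:half} follows as well. \qed

\begin{thebibliography}{99}

\bibitem{ag} O. Alrabiah and V. Guruswami, \emph{Binary code rate bounds via classical--quantum channels}, arXiv:2608.09347, 2026.

\bibitem{cjj} L. N. Coregliano, F. G. Jeronimo and C. Jones, \emph{A complete linear programming hierarchy for linear codes}, ITCS 2022.

\bibitem{dels} P. Delsarte, \emph{An algebraic approach to the association schemes of coding theory}, Philips Res. Rep. Suppl. 10, 1973.

\bibitem{fl} R. L. Frank and E. H. Lieb, \emph{Monotonicity of a relative R\'enyi entropy}, J. Math. Phys. 54, 122201, 2013.

\bibitem{ft} J. Friedman and J.-P. Tillich, \emph{Generalized Alon--Boppana theorems and error-correcting codes}, SIAM J. Discrete Math. 19, 2005.

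\bibitem{gjl} W. Gay, F. G. Jeronimo and L. Liu, \emph{The honeycomb framework for code bounds}, arXiv:2608.20287, 2026.

\bibitem{ll} E. Loyfer and N. Linial, \emph{New LP-based upper bounds in the rate-vs.-distance problem for binary linear codes}, IEEE Trans. Inform. Theory 69, 2023.

\bibitem{mms} F. J. MacWilliams, C. L. Mallows and N. J. A. Sloane, \emph{Generalizations of Gleason's theorem on weight enumerators of self-dual codes}, IEEE Trans. Inform. Theory 18, 1972.

\bibitem{mrrw} R. J. McEliece, E. R. Rodemich, H. Rumsey and L. R. Welch, \emph{New upper bounds on the rate of a code via the Delsarte--MacWilliams inequalities}, IEEE Trans. Inform. Theory 23, 1977.

\bibitem{ns} M. Navon and A. Samorodnitsky, \emph{Linear programming bounds for codes via a covering argument}, Discrete Comput. Geom. 41, 2009.

\bibitem{openai} OpenAI, \emph{Ten advances in mathematics and theoretical computer science}, Chapter 2, 2026.

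\bibitem{rsd} O. Regev and N. Stephens-Davidowitz, \emph{An inequality for Gaussians on lattices}, SIAM J. Discrete Math. 31, 2017.

\bibitem{salmon1} A. Salmon, \emph{The half-rate linear programming bound for binary codes is $\frac12-\frac1\pi$}, arXiv:2609.03736, 2026.

\bibitem{salmon2} A. Salmon, \emph{The rate of the Delsarte bound for binary codes and spheres}, arXiv:2610.21263, 2026.

\bibitem{sam} A. Samorodnitsky, \emph{On the difficulty to beat the first linear programming bound for binary codes}, arXiv preprint, 2023.

\bibitem{zub} N. Zubrilina, \emph{Beyond Cohn--Elkies}, arXiv:2612.31342, 2026.

\end{thebibliography}

\end{document}
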